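\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper, total={6.5in, 9in}, centering]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=cyan]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Valuations of root data without descent]{Valuations of root data for quasi-reductive groups, without descent}
\author{Claude}
\date{Autonomous unpublished manuscript}

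\begin{abstract}
Let $K$ be a field which is henselian for a real valuation and has separable completion, and let $G$ be a quasi-reductive $K$-group. We prove directly that the compatible valuations of the root datum of $G(K)$ form a non-empty affine space. For discrete valuations with perfect residue field, this is the theorem of J.~Louren\c{c}o that provides the Bruhat--Tits building of $G$. Our proof uses no classification of groups, no integral models and no extension of $K$, and it does not assume the reductive case. Its only arithmetic input is M.~Greenberg's theorem on polynomial equations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

F.~Bruhat and J.~Tits attach a building to every valuation of a root datum, cf.~\cite{BT72}. To apply this to an algebraic group over a valued field, one has to show that such a valuation exists. For reductive groups they do so in \cite{BT84} by descending twice, from split to quasi-split groups and then along an unramified extension. The second descent rests on smooth integral models, as does its later treatment by G.~Prasad \cite{Pr20}. Over arbitrary complete fields, the existence problem for reductive groups was settled by B.~M\"uhlherr, K.~Struyve and H.~Van Maldeghem \cite{MSV14,St14}, by Galois descent and an inspection of the Tits indices.

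A smooth connected affine group over a field $K$ is \emph{quasi-reductive} if it has no non-trivial split unipotent normal $K$-subgroup. Its rational points still carry a root datum, by the theory of A.~Borel and J.~Tits as established by B.~Conrad, O.~Gabber and G.~Prasad in \cite[App.~C]{CGP15}. M.~Solleveld \cite{Sol18} constructed buildings for these groups over local fields. J.~Louren\c{c}o \cite[Th.~1.1]{Lou22} proved the following theorem when $\omega$ is discrete and the residue field is perfect. (For discrete $\omega$, separability of $\widehat K/K$ means that the valuation ring is excellent.)

\begin{thm}\label{main}
Let $K$ be a field which is henselian for a non-trivial valuation $\omega\colon K^\times\to\RR$, with $\widehat K/K$ separable. Let $G$ be a quasi-reductive $K$-group, $S$ a maximal split torus, $Z$ its centraliser, $\Phi=\Phi(G,S)$, and $V\subseteq X_*(S)\otimes\RR$ the span of $\Phi^\vee$. Call a valuation $\varphi$ of the root datum $(Z(K),U_a(K))_{a\in\Phi}$ compatible with $\omega$ if
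\[
\varphi_a(zuz^{-1})=\varphi_a(u)+\omega(a(z))\qquad(a\in\Phi,\ z\in Z(K),\ u\in U_a(K)).
\]
Then compatible valuations exist, and $V$ acts simply transitively on them by $(\varphi+y)_a=\varphi_a+a(y)$.
\end{thm}

The proof in \cite{Lou22} uses the classification of pseudo-reductive groups, both to write down valuations of quasi-split groups and to see that $G$ becomes quasi-split over $K^{\mathrm{nr}}$. It then builds parahoric group schemes from N\'eron models and birational group laws, describes their special fibres, and applies the descent theorem of \cite[\S 9]{BT72}. A note added in proof shortens the quasi-split case, and allows imperfect residue fields there, by pulling back a valuation from the geometric reductive quotient. That route takes the reductive theory as input and still needs the descent.

We work with $G(K)$ throughout. There is only one possible candidate for $\varphi$: each non-trivial $u\in U_a(K)$ gives an element $m(u)$ of the normaliser of $S$, which acts on $V$ as an affine reflection, and $\varphi_a(u)$ must record the position of its wall, cf.~\cite[6.2.12]{BT72} and \cite[1.2--1.4]{Ti79}. Two axioms are not formal, namely the ultrametric inequality and the commutator estimate. Greenberg's theorem shows that they can fail only by a bounded amount. The point of this paper is that any failure can be amplified.

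The model is the classical criterion for an absolute value on a field to be non-archimedean: if $1=s+t$ with $|s|,|t|<1$, then $1=(s+t)^n$ is a sum of arbitrarily small terms. In a root group we replace multiplication by an inversion formula, a form of Hua's identity familiar from Moufang sets, cf.~\cite{DS09}. In rank two we use a computation of Tits for Moufang polygons, cf.~\cite[Ch.~6]{TW02}. Both are reproved below. The integral models and affine Grassmannians of \cite[Th.~1.2 and 1.3]{Lou22} are neither used nor treated here.

\subsection*{Leitfaden}
Section~\ref{s:groups} states the results that we quote. Section~\ref{s:ultra} defines the candidate valuations and proves the ultrametric inequality. Section~\ref{s:comm} proves the commutator estimate and shows that there are no other compatible valuations.

\subsection*{Notations}
We keep the notation of Theorem~\ref{main}. We write $\oh$ for the valuation ring and $|t|=e^{-\omega(t)}$, and we fix $\varpi\in K$ with $0<|\varpi|<1$. A set of $K$-points of an affine variety is \emph{bounded} if every regular function is bounded on it. We put $N=N_G(S)$, $U_a^*=U_a(K)\setminus\{1\}$, ${}^gh=ghg^{-1}$ and $[g,h]=ghg^{-1}h^{-1}$. The weight spaces of $S$ in $\gf=\mathrm{Lie}\,G$ are the $\gf_\chi$.

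\section{Reminders on root data and valued fields}\label{s:groups}

This section collects the standard facts that give Theorem~\ref{main} its meaning, together with the one arithmetic result that we need.

\subsection{}\label{ss:structure}
The following hold over any field, cf.~\cite[Th.~C.2.15, C.2.21--C.2.28 and \S 3.3]{CGP15}.

\begin{enumerate}[label=(R\arabic*),leftmargin=1.3cm]
\item $\Phi$ is a root system, possibly non-reduced, whose coroots lie in $X_*(S)$. Its Weyl group $W$ is $N(K)/Z(K)$. If $n\in N(K)$ has image $\bar n\in W$, then ${}^nU_a=U_{\bar na}$. We write $M_a\subseteq N(K)$ for the coset lying over the reflection $r_a$.

\item $U_a$ is smooth, connected and unipotent, with Lie algebra $\gf_a\oplus\gf_{2a}$. Its regular functions vanishing at $1$ are spanned by functions $f$ with $f({}^su)=a(s)^df(u)$ for $s\in S$ and some integer $d\geq1$. The subgroup $U_{2a}$ (trivial if $2a\notin\Phi$) is central in $U_a$. There is a unique $S$-equivariant isomorphism $U_a/U_{2a}\cong\gf_a$ inducing the identity on Lie algebras, and it gives a surjection $\ell_a\colon U_a(K)\to\gf_a$ with kernel $U_{2a}(K)$.

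\item Let $a_i$, $i\in\ZZ/2n$, be the non-divisible roots of a plane spanned by roots, in cyclic order; thus $n\in\{2,3,4,6\}$. For $0\leq j-i<n$, multiplication is an isomorphism of varieties from $U_{a_i}\times\dots\times U_{a_j}$ onto a closed subgroup. For non-proportional roots $a,b$, the group $[U_a(K),U_b(K)]$ lies in the product, in cyclic order, of the $U_{pa+qb}(K)$ with $p,q\geq1$ integers and $pa+qb\in\Phi$.

\item Every $u\in U_a^*$ is uniquely a product $u=vmv'$ with $v,v'\in U_{-a}(K)$ and $m\in M_a$. Moreover $v,v'\neq1$.
\end{enumerate}

By (R2), $\Ad(u)-1$ raises weights by positive multiples of $a$ for $u\in U_a(K)$. The part that raises them by $a$ is $\ad\ell_a(u)$. Indeed, it is additive in $u$ and homogeneous of weight $a$, so it is a linear function on $U_a/U_{2a}=\gf_a$ and equals its differential.

In (R4) we put $m(u)=m$ and $\tau(u)=v$. For $u\in U_{2a}^*$, the decompositions relative to $a$ and $2a$ agree by uniqueness. The equations
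\begin{equation}\label{three}
u=v\,m\,v',\qquad u^{-1}=v'^{-1}\,m^{-1}\,v^{-1},\qquad v=u\,m^{-1}\,({}^mv')^{-1}
\end{equation}
are all of the form (R4). Hence $\tau$ is an involution exchanging $U_a^*$ and $U_{-a}^*$, we have $v'=\tau(u^{-1})^{-1}$, and $m(u^{-1})=m(\tau u)=m(u)^{-1}$. Substituting (R4) for two distinct elements $u_1,u_2\in U_a^*$, and then for $\tau(u_1)^{-1}\tau(u_2)$, gives
\begin{equation}\label{hua}
m(u_1^{-1}u_2)=m(u_1)^{-1}\,m\bigl(\tau(u_1)^{-1}\tau(u_2)\bigr)\,m(u_2).
\end{equation}

\subsection{}
Restriction identifies $X_K^*(Z)\otimes\QQ$ with $X^*(S)\otimes\QQ$. This defines $\omega(\chi(z))$ by linearity for $\chi\in X^*(S)$ and $z\in Z(K)$.

\begin{defn}[F.~Bruhat and J.~Tits, {\cite[6.2.1]{BT72}}]
A \emph{valuation} of the root datum is a family of maps $\varphi_a\colon U_a(K)\to\RR\cup\{\infty\}$, $a\in\Phi$, with the following properties, where $U_{a,k}=\varphi_a^{-1}([k,\infty])$.
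\begin{enumerate}[label=(V\arabic*),start=0,leftmargin=1.3cm]
\item Each $\varphi_a$ takes at least three values.
\item Each $U_{a,k}$ is a subgroup, and $U_{a,\infty}=\{1\}$.
\item For $m\in M_a$, the function $v\mapsto\varphi_{-a}(v)-\varphi_a({}^mv)$ is constant on $U_{-a}^*$.
\item If $b\notin-\RR_{>0}a$, then $[U_{a,k},U_{b,l}]$ lies in the group generated by the $U_{pa+qb,pk+ql}$ with $p,q\geq1$ integers and $pa+qb\in\Phi$.
\item If $a,2a\in\Phi$, then $\varphi_{2a}$ is the restriction of $2\varphi_a$.
\item If $u\in U_a(K)$, $u',u''\in U_{-a}(K)$ and $u'uu''\in M_a$, then $\varphi_{-a}(u')=-\varphi_a(u)$.
\end{enumerate}
\end{defn}

Henselianity and the separability of $\widehat K/K$ enter only through the next result. It is proved in \cite{Gr66} for discrete $\omega$, and in \cite[Cor.~1.2.2]{MB12} in general.

\begin{thm}[M.~Greenberg, L.~Moret-Bailly]\label{greenberg}
If a finite system of polynomial equations over $\oh$ has a solution modulo every power of $\varpi$, then it has a solution in $\oh$.
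\end{thm}

\section{Reflections, boundedness and the ultrametric inequality}\label{s:ultra}

We attach a family of functions $\varphi^x$ to each point $x\in V$ and verify all the axioms except (V3).

\subsection{}
Define $\nu\colon Z(K)\to V$ by $a(\nu(z))=-\omega(a(z))$ for all $a\in\Phi$. This is a homomorphism, and $\nu({}^nz)=\bar n\nu(z)$. Choose representatives $n_w\in N(K)$ of the elements $w\in W$ and put
\[
c(n)=\frac1{|W|}\sum_{w\in W}\nu(n\,n_w\,n_{\bar nw}^{-1}).
\]
Then $c(nn')=c(n)+\bar nc(n')$, and $c=\nu$ on $Z(K)$. So $nx:=\bar nx+c(n)$ is an affine action of $N(K)$ on $V$, in which $z\in Z(K)$ translates by $\nu(z)$.

\begin{lem}
For $u\in U_a^*$, the element $m=m(u)$ acts on $V$ as a reflection.
\end{lem}

\begin{proof}
Its linear part is $r_a$, so we need $\nu(m^2)=0$. This vector is fixed by $r_a$, hence killed by $a$. For $b\in\Phi$, the space $E=\bigoplus_{j\in\ZZ}\gf_{b+ja}$ is stable under $Z$ and under the unipotent groups $U_{\pm a}$, so $\det(m^2\mid E)=1$. The character $\det_E$ of $Z$ restricts on $S$ to $(\dim E)b$ plus a multiple of $a$. Hence $b$ also kills $\nu(m^2)$.
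\end{proof}

\begin{defn}
The \emph{wall} $\partial u$ of $u\in U_a^*$ is the fixed hyperplane of $m(u)$. For $x\in V$ we put $\varphi^x_a(1)=\infty$ and define $\varphi_a^x(u)\in\RR$ by
\[
m(u)x=x-\varphi_a^x(u)\,a^\vee .
\]
When $a$ is non-divisible and $x$ is understood, we write $|u|=e^{-\varphi_a^x(u)}$ for $u\in U_a(K)$.
\end{defn}

The definition gives, for $y\in V$, $n\in N(K)$ and $u,u_0\in U_a^*$,
\begin{gather}
\varphi_a^{x+y}=\varphi_a^x+a(y),\qquad \varphi^{nx}_{\bar na}({}^nu)=\varphi_a^x(u),\label{equiv}\\
2\varphi_a^x(u)-2\varphi_a^x(u_0)=\omega\bigl(a(m(u)m(u_0)^{-1})\bigr).\label{diff}
\end{gather}
By \eqref{three}, the elements $u$, $u^{-1}$, $v$ and $v'$ have the same wall. Together with \eqref{hua}, whose right side is a product of three reflections in parallel walls, this yields
\begin{equation}\label{inv}
|u^{-1}|=|u|,\qquad|\tau(u)|=\frac1{|u|},\qquad
|\tau(u_1)^{-1}\tau(u_2)|=\frac{|u_1^{-1}u_2|}{|u_1|\,|u_2|}.
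\end{equation}

\begin{propn}\label{formal}
The family $\varphi^x$ is compatible with $\omega$ and satisfies \emph{(V0)}, \emph{(V2)}, \emph{(V4)} and \emph{(V5)}.
\end{propn}

\begin{proof}
Compatibility and (V2) follow from \eqref{equiv}, with $n\in Z(K)$ and $n\in M_a$ respectively. Conjugating by powers of $a^\vee(\varpi)$ gives (V0). Axiom (V4) holds because $(2a)^\vee=a^\vee/2$. In (V5) we have $u'=\tau(u)^{-1}$, which has the same wall as $u$.
\end{proof}

\subsection{}
For the rest of this section, $a$ is a non-divisible root. We first prove the ultrametric inequality up to a constant that does not depend on the number of factors.

\begin{lem}\label{bounded}
A subset of $U_a(K)$ is bounded if and only if $|\cdot|$ is bounded on it. There is a constant $C$ such that $|u_1\cdots u_r|\leq C\max_i|u_i|$ for all $r$ and all $u_i\in U_a(K)$.
\end{lem}

\begin{proof}
Let $b$ be the longest root among $a$ and $2a$. Let $q(u)$ be the determinant, in fixed bases, of the block $\gf_{-b}\to\gf_b$ of $\Ad(u)$. This is a regular function on $U_a$. For $u\in U_a^*$ the block equals $\Ad(m(u))$, by (R4). Thus $q$ has no zero on $U_a^*$, and $q(u)/q(u_0)=\det(m(u)m(u_0)^{-1}\mid\gf_b)$. By \eqref{diff}, $|q(u)|$ is a constant multiple of a positive power of $|u|$.

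Embed $G$ in a general linear group so that $S$ is diagonal. Let $f_i(u)$ be those entries of $u-1$ that do not vanish identically on $U_a$. They are coordinates on $U_a$, of weights $d_ia$ with $d_i\geq1$. Put $\rho(u)=\max_i|f_i(u)|^{1/d_i}$. Since weights add under matrix multiplication, $\rho(uu')\leq\max(\rho(u),\rho(u'))$. It therefore suffices to bound $|u|/\rho(u)$ above and away from zero on $U_a^*$.

This ratio is invariant under conjugation by $a^\vee(\varpi)$, so we may assume $|\varpi|^2\leq\rho(u)\leq1$. Then $q(u)$ is bounded. Suppose that it takes arbitrarily small values. Then, for some $i$, the equations of $U_a$ together with $q=0$ and $Tf_i=\varpi^{2d_i}$, where $T$ is a new variable and denominators are cleared, are solvable modulo every power of $\varpi$. Theorem~\ref{greenberg} gives a zero of $q$ in $U_a^*$, a contradiction.
\end{proof}

\subsection{}\label{ss:mult}
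Suppose in this subsection that $2a\in\Phi$. We need two special cases of the ultrametric inequality, which we read off from the adjoint representation. Everything said of $a$ applies equally to $-a$.

Write $\gf_j=\gf_{ja}$ for $-2\leq j\leq2$, and $g_{i,j}\colon\gf_j\to\gf_i$ for the blocks of $\Ad(g)$. For $m\in M_a$ we abbreviate $\Ad(m)$ to $m$. Put $\dot u=\ell_{\pm a}(u)\in\gf_{\pm1}$ for $u\in U_{\pm a}(K)$. The cocharacter $\lambda=(2a)^\vee$ acts on $\gf_j$ with weight $j$. For $X\in\gf_{\pm1}$ define
\[
\|X\|=\inf\bigl\{\max_i|u_i| : X=\dot u_1+\dots+\dot u_r,\ u_i\in U_{\pm a}(K)\bigr\}.
\]
This function is ultrametric, and conjugation by $\lambda(t)$ shows that $\|tX\|=|t|\,\|X\|$. Its balls are bounded by Lemma~\ref{bounded}, so it is a norm equivalent to a coordinate norm. For $B$ of even degree, let $\|B\|$ be the operator norm of $\ad B$ on $\gf_{-1}\oplus\gf_1$, where the sum has the maximum norm. This is a seminorm. By definition and the Jacobi identity,
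\begin{equation}\label{even}
\|[B,X]\|\leq\|B\|\,\|X\|\qquad\text{for $B$ of even degree and $X$ of any degree.}
\end{equation}
We write $\|g_{i,j}\|\in[0,\infty]$ for the operator norm of a block.

Replacing $x$ by $x+y$ multiplies the seminorm on $\gf_j$ by $e^{-ja(y)}$. So a homogeneous estimate about $u=vmv'\in U_a^*$ can be checked with $x\in\partial u$. In that case $|u|=|v|=|v'|=1$, and $m\colon\gf_j\to\gf_{-j}$ is an isometry by \eqref{equiv}.

For instance, $u_{2,-2}=m$. If $\eta\in U_{2a}^*$, its two outer factors lie in $U_{-2a}(K)$, so on $\gf_{-1}$ we have $\ad\ell_{2a}(\eta)=\eta_{1,-1}=m(\eta)$. Hence, for $Y\in\gf_{-2}$ and $X\in\gf_{-1}$,
\begin{equation}\label{simil}
\|u_{2,-2}Y\|=|u|^4\|Y\|,\qquad
\|[\ell_{2a}(\eta),X]\|=|\eta|^2\|X\|,\qquad\|\ell_{2a}(\eta)\|=|\eta|^2 .
\end{equation}
As $\ell_{2a}$ is onto, $\|\cdot\|$ is a norm on $\gf_2$, and \eqref{even} is an equality on $\gf_2\times\gf_{-1}$.

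Let $H=d\lambda(1)\in\gf_0$, so that $\|H\|=1$. Write $\Ad(u)=1+A_1+A_2+\cdots$ according to degree. Then $\Ad(u^{-1})=1-A_1+(A_1^2-A_2)+\cdots$. Taking the part of degree two in $\ad(\Ad(u)H)=\Ad(u)\ad(H)\Ad(u^{-1})$ gives
\begin{equation}\label{H}
\ad(u_{2,0}H)=A_1^2-2A_2,\qquad\text{whence}\qquad
(u^{-1})_{2,0}=u_{2,0}+\ad(u_{2,0}H)|_{\gf_0}.
\end{equation}

\begin{lem}\label{block}
For $u\in U_a^*$ we have $\|u_{2,0}\|\leq|u|^2$.
\end{lem}

\begin{proof}
Take $x\in\partial u$. If $\dot u=0$, then $u_{2,0}=\ad\ell_{2a}(u)$, and \eqref{even} and \eqref{simil} apply. So assume $\dot u\neq0$. From $u=vmv'$ we get, for $B\in\gf_0$,
\begin{equation}\label{blocks}
u_{2,0}=m\,v'_{-2,0},\qquad[\dot u,B]=m[\dot v',B]+[\dot v,u_{2,0}B].
\end{equation}
Put $\gamma(u)=\|u_{2,0}\|$, and $\gamma(w)=\|w_{-2,0}\|$ for $w\in U_{-a}^*$. By \eqref{H} and \eqref{even}, $\gamma$ does not increase under inversion, so it is invariant under inversion. The first identity in \eqref{blocks}, for $u$ and for $u^{-1}$, then shows that $\gamma(u)=\gamma(v')=\gamma(v)$.

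If $\|\dot v\|$ is the largest of $\|\dot u\|$, $\|\dot v\|$, $\|\dot v'\|$, the second identity gives
\[
\|\dot v\|\,\|u_{2,0}B\|=\|[\dot v,u_{2,0}B]\|\leq\|\dot v\|\,\|B\|,
\]
so $\gamma(u)\leq1$. If the largest is $\|\dot v'\|$ or $\|\dot u\|$, apply the same argument to the second or third equation of \eqref{three}. It gives $\gamma(u^{-1})\leq1$ or $\gamma(v)\leq1$.
\end{proof}

\begin{cor}\label{central}
Let $\sigma$ be conjugation by $\lambda(-1)$. For $u\in U_a(K)$ and $\eta\in U_{2a}(K)$,
\[
|u\eta|\leq\max(|u|,|\eta|),\qquad u\sigma(u)\in U_{2a}(K),\qquad|u\sigma(u)|\leq|u|.
\]
\end{cor}

\begin{proof}
We have $(u\eta)_{2,-2}=u_{2,-2}+u_{2,0}\ad\ell_{2a}(\eta)+\eta_{2,-2}$. By \eqref{simil} and the lemma, $|u\eta|^4\leq\max(|u|^4,|u|^2|\eta|^2,|\eta|^4)$. Next, $\ell_a(u\sigma(u))=\dot u-\dot u=0$, and the part of degree two of $\Ad(u\sigma(u))$ is $2A_2-A_1^2$. So $|u\sigma(u)|^2=\|u_{2,0}H\|\leq|u|^2$, by \eqref{simil}, \eqref{H} and the lemma.
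\end{proof}

\subsection{}
We return to an arbitrary non-divisible root $a$ and remove the constant from Lemma~\ref{bounded}.

\begin{propn}\label{ultra}
For $u,v\in U_a(K)$ we have $|uv|\leq\max(|u|,|v|)$. Hence $\varphi^x$ satisfies \emph{(V1)}.
\end{propn}

\begin{proof}
Fix $0<c<1$. Call a pair $(u,v)$ of elements of $U_a^*$, or of $U_{-a}^*$, \emph{bad} if $\max(|u|,|v|)\leq c|uv|$. We must show that there are no bad pairs.

\emph{Step 1: if $(w^{-1},p)$ is bad, then $(w,p')$ is bad for some $p'$.} If $2a\notin\Phi$, the root groups $U_{\pm a}$ are commutative and we take $p'=p^{-1}$. Otherwise take $p'=\sigma(p)$, and put $\eta=w\sigma(w)$. The automorphism $\sigma$ preserves $|\cdot|$, and $\sigma(w^{-1}p)=wp'\eta^{-1}$ since $\eta$ is central. Corollary~\ref{central} gives $|w^{-1}p|\leq\max(|wp'|,|w|)$. As $|w|<|w^{-1}p|$, it follows that $|wp'|\geq|w^{-1}p|$.

\emph{Step 2: each member of a bad pair $(u,v)$ is the product of a bad pair.} Put $w=\tau(v)$ and $p=\tau(u^{-1})$. By \eqref{inv},
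\[
|w|=\frac1{|v|},\qquad|p|=\frac1{|u|},\qquad|w^{-1}p|=\frac{|uv|}{|u|\,|v|},
\]
so $(w^{-1},p)$ is bad. Take $p'$ as in Step 1, and put $v_1=\tau(wp')$ and $v_2=v_1^{-1}v$. Since $v=\tau(w)$, \eqref{inv} gives
\[
|v_1|=\frac1{|wp'|}\leq c|v|,\qquad|v_2|=\frac{|p'|}{|wp'|\,|w|}\leq c|v|.
\]
Thus $(v_1,v_2)$ is bad, with product $v$. For $u$, apply this to the bad pair $(v^{-1},u^{-1})$ and take inverses.

If $(u,v)$ is bad, repeating Step 2 writes $uv$ as a product of $2^n$ elements of size at most $c^n|uv|$. Lemma~\ref{bounded} gives $|uv|\leq Cc^n|uv|$ for all $n$, which is absurd. Axiom (V1) follows, using $|u^{-1}|=|u|$ and, for divisible roots, (V4).
\end{proof}

\section{Commutators and the apartment}\label{s:comm}

We prove (V3), first for proportional roots and then for the others, and we finish by determining all compatible valuations.

\subsection{}
Let $a,b$ be positively proportional roots. By (R2), the groups $U_a$ and $U_b$ commute unless $a=b$ and $2a\in\Phi$. In that case (V3) is the following statement.

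\begin{propn}\label{heis}
If $2a\in\Phi$, then $|[u,u']|^2\leq|u|\,|u'|$ for all $u,u'\in U_a^*$.
\end{propn}

\begin{proof}
We use the notation of \S\ref{ss:mult}. The part of degree two of $\Ad([u,u'])$ is $\ad[\dot u,\dot u']$. By \eqref{simil}, $\ell_{2a}([u,u'])=[\dot u,\dot u']$, and this element has norm $|[u,u']|^2$. So we must show that
\[
\eps=\sup_{u,u'\in U_a^*}\frac{\|[\dot u,\dot u']\|}{|u|\,|u'|}
\]
is at most $1$. This number does not depend on $x$, and it is the same for $-a$ by \eqref{equiv}. The ratio is unchanged when one of $u,u'$ is conjugated by $\lambda(\varpi)$. So we may restrict to $|\varpi|\leq|u|,|u'|\leq1$, and Proposition~\ref{ultra} shows that $\eps$ is finite. By bilinearity, $\|[X,X']\|\leq\eps\|X\|\,\|X'\|$ on $\gf_1\times\gf_1$ and on $\gf_{-1}\times\gf_{-1}$.

Suppose that $\eps>1$. We claim that, for $u\in U_a^*$ and symmetrically for $U_{-a}^*$,
\begin{equation}\label{est}
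\|u_{1,-2}\|\leq|u|^3,\qquad\|u_{2,-1}\|\leq\eps|u|^3,\qquad\|u_{0,-2}\|\leq\eps|u|^2 .
\end{equation}
Take $x\in\partial u$. From $u=vmv'$ we get
\[
u_{1,-2}=\ad(\dot v)\,m,\qquad u_{2,-1}=m\ad(\dot v'),\qquad u_{1,-1}=m+\ad(\dot v)\,m\ad(\dot v').
\]
This gives the first two estimates, and also $\|u_{1,-1}\|\leq\eps$. For $Y\in\gf_{-2}$ and $X\in\gf_1$, the part of degree one in $[\Ad(u)Y,X]=\Ad(u)[Y,X-[\dot u,X]]$ is
\[
[u_{0,-2}Y,X]=u_{1,-1}[Y,X]-[\dot u,[Y,[\dot u,X]]].
\]
Its norm is at most $\eps\|Y\|\,\|X\|$. For $X\in\gf_{-1}$ we get the same bound by writing $u_{0,-2}Y=v_{0,2}(mY)$ and making this computation for $v$. This proves \eqref{est}.

Now choose $u,u'$ such that $Y=[\dot u,\dot u']$ satisfies $\|Y\|>\sqrt\eps\,|u|\,|u'|$. Put $\eta=[u,u']$ and take $x\in\partial\eta$, so that $\|Y\|=1$. The element $g=m(\eta)^{-1}u'm(\eta)\in U_{-a}^*$ satisfies
\[
[Y,\dot g]=m(\eta)\dot g=\dot u',\qquad s:=|u|\,|g|=|u|\,|u'|<\eps^{-1/2}.
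\]
In the sum $(ug)_{2,2}Y=\sum_ju_{2,j}\,g_{j,2}Y$, the term $j=2$ is $Y$ and the term $j=1$ is $[\dot u,[\dot g,Y]]=-Y$. These cancel. Bounding the terms $j=0,-1,-2$ by Lemma~\ref{block}, \eqref{est} and \eqref{simil}, we find
\[
\|(ug)_{2,2}Y\|\leq\max(\eps s^2,\eps s^3,s^4)<1 .
\]
On the other hand, $g\in\tau(g)m(g)U_a(K)$ and $U_a$ fixes $Y$, so $(ug)_{2,2}Y=(u\tau(g))_{2,-2}\,m(g)Y$. By \eqref{simil}, this vector has norm $|u\tau(g)|^4|g|^4$. Since $|u|<|g|^{-1}=|\tau(g)|$, Proposition~\ref{ultra} gives $|u\tau(g)|=|g|^{-1}$. So the norm is $1$, a contradiction.
\end{proof}

\subsection{}
Fix a plane spanned by roots, number its non-divisible roots as in (R3), and put $U_i=U_{a_i}(K)$. For $0<j-i<n$, the commutator of an element of $U_i$ with an element of $U_j$ is uniquely a product of \emph{components} in $U_{i+1},\dots,U_{j-1}$. In particular, $U_i$ and $U_{i+1}$ commute. The elements of $M_{a_1}$ conjugate $U_j$ to $U_{n+2-j}$.

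\begin{lem}[after J.~Tits]\label{rotate}
Let $n\geq3$, $u_1\in U_1^*$ and $u_n\in U_n^*$, and write $[u_1,u_n]=u_2\cdots u_{n-1}$. Then every component $u_i$ is non-trivial, and its wall contains $\partial u_1\cap\partial u_n$.
\end{lem}

\begin{proof}
Write $u_1=vmv'$ with $v,v'\in U_{n+1}$, and put $h={}^mu_n\in U_2^*$. Since $v'$ commutes with $u_n$,
\[
u_2\cdots u_n={}^{u_1}u_n={}^vh=h\,[h^{-1},v].
\]
Hence $u_2=h$ and $[u_2^{-1},v]=u_3\cdots u_n$. A point of $\partial u_1\cap\partial u_n$ is fixed by $m$, so it lies on $\partial u_2$ and on $\partial v$. Now repeat with the pair $(u_2^{-1},v)\in U_2^*\times U_{n+1}^*$ to treat $u_3$, and so on.
\end{proof}

\begin{propn}\label{comm}
The families $\varphi^x$ satisfy \emph{(V3)} for non-proportional roots.
\end{propn}

\begin{proof}
Give $V$ a $W$-invariant Euclidean metric. For $x\in V$ and $w\in U_c(K)$, let $\delta(w)$ be the distance from $x$ to the set $\{y:\varphi^y_c(w)\geq0\}$. Within one root group, $\delta(w^{-1})=\delta(w)$ and $\delta(ww')\leq\max(\delta(w),\delta(w'))$, by (V1).

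It suffices to prove that $\delta(w)=0$ whenever $w$ is a component of $[u,u']$ with
\begin{equation}\label{data}
u\in U_i^*,\qquad u'\in U_j^*,\qquad 0<j-i<n,\qquad x\in\partial u\cap\partial u'.
\end{equation}
Indeed, suppose that $u\in U_a^*$ and $u'\in U_b^*$, where $a,b$ may be divisible. By (R3), a non-trivial component $w$ lies in some $U_{pa+qb}(K)$. If $\delta(w)=0$, then \eqref{equiv} gives $\varphi^y_{pa+qb}(w)\geq p\varphi_a^y(u)+q\varphi_b^y(u')$ for every $y\in V$.

For $j-i=1$ the commutator is trivial, and for $j-i=n-1\geq 2$ Lemma~\ref{rotate} applies. For $n=6$ and $j-i=3$ the commutator is again trivial, since no $pa_i+qa_j$ with $p,q\geq1$ is a root. There remain the cases $n\in\{4,6\}$ and $j-i\in\{2,n-2\}$, which we treat together.

Let $u=vmv'\in U_1^*$, $g\in U_{n-1}^*$ and $x\in\partial u\cap\partial g$. Put
\[
h={}^mg\in U_3,\qquad z_n=[g^{-1},v'^{-1}]\in U_n,\qquad[u,z_n]=z_2\cdots z_{n-1}.
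\]
The walls of $v$, $v'$ and $h$ pass through $x$. Up to renumbering, $(u,g^{-1})$ is an arbitrary pair with $j-i=n-2$. Likewise $(g^{-1},v'^{-1})$ is an arbitrary pair with $j-i=2$, because $u\mapsto v'$ is bijective. Conjugating $g$ by $uv'^{-1}=vm$ gives ${}^u(gz_n)={}^vh$, that is,
\begin{equation}\label{rel}
z_2\cdots z_n=[u,g^{-1}]\;g^{-1}h\;[h^{-1},v].
\end{equation}
If $z_n\neq1$, Lemma~\ref{rotate} provides a point $x_0\in\partial u$ on the walls of all the $z_i$. Then $\varphi_{a_i}^x(z_i)=a_i(x-x_0)$ and $a_1(x-x_0)=0$. Hence there is a number $t\geq0$ such that
\begin{equation}\label{sine}
\delta(z_i)=t\sin\frac{(i-1)\pi}{n}\qquad(2\leq i\leq n).
\end{equation}
If $z_n=1$, this holds with $t=0$.

Let $n=4$. Then \eqref{rel} gives $z_2=[u,g^{-1}]$ and $z_3=g^{-1}h$. So $t=\delta(z_3)=0$, and $\delta([u,g^{-1}])=0$ as required.

Let $n=6$, and let $\eps$ be the supremum of $\delta(w)$ over all data \eqref{data} and all components $w$. It is finite. Indeed, $S(K)$ acts cocompactly on $V$, so we may keep $x$ in a compact set. Then $u$ and $u'$ stay bounded by Lemma~\ref{bounded}. So do the components $w$ by (R3), and hence so does $\delta(w)$.

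Write $[u,g^{-1}]=y_2y_3y_4$ and $[h^{-1},v]=y_4'y_5'y_6'$. Substituting $g^{-1}h=h\,[h^{-1},g^{-1}]\,g^{-1}$ in \eqref{rel} and comparing components gives
\[
z_2=y_2,\qquad z_3=y_3h,\qquad z_4=y_4\,[h^{-1},g^{-1}]\,y_4'.
\]
Each of the three factors of $z_4$ is a component of the kind occurring in the definition of $\eps$, so $t=\delta(z_4)\leq\eps$. By \eqref{sine}, the numbers $\delta(z_6)$, $\delta(y_2)$ and $\delta(y_3)$ are at most $\frac{\sqrt3}2\eps$. So is $\delta(y_4)$, because reversing the cyclic order puts $y_4^{-1}$ in the role of $y_2$. We have now bounded every component with $j-i\in\{2,4\}$. Therefore $\eps\leq\frac{\sqrt3}2\eps$, and $\eps=0$.
\end{proof}

\subsection{}
It remains to assemble these results and to prove uniqueness, for which compare \cite[6.2.12]{BT72}.

\begin{proof}[Proof of Theorem~\ref{main}]
By Propositions~\ref{formal}, \ref{ultra}, \ref{heis} and~\ref{comm}, each $\varphi^x$ is a compatible valuation. By \eqref{equiv} we have $\varphi^x+y=\varphi^{x+y}$, and the $\varphi^x$ are distinct because the roots separate the points of $V$. Let $\psi$ be any compatible valuation. We show that it is one of them.

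Let $u=vmv'\in U_a^*$. Axioms (V1) and (V5), applied to $u$ and $u^{-1}$, show that both outer factors have value $-\psi_a(u)$. The third equation of \eqref{three} then gives $\psi_a({}^mv')=\psi_a(u)$. So the constant in (V2) for $m(u)$ is $-2\psi_a(u)$. By compatibility, replacing $m$ by $zm$ with $z\in Z(K)$ lowers this constant by $\omega(a(z))$. Hence $\psi$ satisfies \eqref{diff}, and $\psi_a-\varphi_a^x$ is a constant $k_a$ on $U_a^*$. By (V5) and (V4), $k_{-a}=-k_a$, and $k_{2a}=2k_a$ if $2a\in\Phi$.

We claim that $a\mapsto k_a$ is linear on the roots of each plane. This is clear if $n=2$. Otherwise take $u_1,\dots,u_n$ as in Lemma~\ref{rotate}. For $1<i<n$ write $a_i=p_ia_1+q_ia_n$, and let $X_i\subseteq U_i$ be the subgroup defined by
\[
\psi_{a_i}\geq p_i\psi_{a_1}(u_1)+q_i\psi_{a_n}(u_n).
\]
By (V3) and (V4), each $X_i$ normalises the group generated by the later ones. So $X_2\cdots X_{n-1}$ is a group, and it contains $[u_1,u_n]$. Thus $u_i\in X_i$. By Lemma~\ref{rotate}, $\varphi^x_{a_i}(u_i)=p_i\varphi^x_{a_1}(u_1)+q_i\varphi^x_{a_n}(u_n)$. Subtracting, we get $k_{a_i}\geq p_ik_{a_1}+q_ik_{a_n}$. The opposite roots give the reverse inequality, which proves the claim.

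Choose $x$ so that $k$ vanishes on a basis of $\Phi$. By the claim, $k_{r_a(b)}=k_b-\langle b,a^\vee\rangle k_a$ for all $a,b\in\Phi$. So $k$ vanishes on the $W$-orbit of the basis, and hence on $\Phi$. Thus $\psi=\varphi^x$.
\end{proof}

The affine space of Theorem~\ref{main} is the apartment of $S$. The construction of \cite[7.4]{BT72}, applied to any of its points, yields the building of $G(K)$.

\end{document}
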